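\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb,cite}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}
\title{The Optimal Rate and the Strong Converse for Visible Compression of Two Mixed States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we solve the visible compression problem of Barnum, Caves, Fuchs, Jozsa, and Schumacher (2000) for every source that emits two mixed states, commuting or not. The optimal rate is the entropy of a mixture of two pure states whose overlap is the fidelity of the two signals. Below this rate, the fidelity of every code decays exponentially. We also give a single-letter formula for the whole tradeoff between classical and quantum communication. For two symmetric coins we evaluate it in closed form, obtaining a curve that ends at Wyner's common information. It follows from our argument that the entanglement of purification of a binary classical-quantum state is additive with every other state. The proofs combine the two-row entropy inequality of Adesso and Fang (2026) with complex interpolation and with a uniqueness theorem for the maximizer of a Lagrangian.
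\end{abstract}

\section{Introduction}

Let a memoryless source emit the state $\rho_x$ on $B=\mathbb{C}^d$ with probability $p_x$, where $x\in\{0,1\}$. We identify the source with the classical-quantum (cq) state
\[
\omega_{XB}=\sum_{x}p_x|x\rangle\langle x|\otimes\rho_x .
\]
Write $F(\rho,\sigma):=\|\sqrt\rho\sqrt\sigma\|_1$ for the fidelity, $S$ for the von Neumann entropy, and $h$ for the binary entropy.\footnote{Logarithms are natural, all spaces are finite-dimensional, and $\|\cdot\|_q$ is the Schatten $q$-norm.} Define
\begin{align*}
\mathcal{E}(c)&:=h\Big(\frac{1+\sqrt{1-c^2}}{2}\Big),\qquad c\in[0,1],\\
G(\omega)&:=\mathcal{E}\Big(2\sqrt{p_0p_1\big(1-F(\rho_0,\rho_1)^2\big)}\Big).
\end{align*}
Thus $G(\omega)$ is the entropy of a mixture, with weights $p_0,p_1$, of two pure states with overlap $F(\rho_0,\rho_1)$. It is continuous in $\omega$.

In an \emph{$(n,L,D)$ visible code}, the encoder is told the sequence $x^n$. It sends a classical message in $\{1,\dots,L\}$, possibly chosen at random, together with a state on $\mathbb{C}^D$. The decoder applies a channel depending on the message and outputs a state $\sigma_{x^n}$ on $B^n$. Neither randomness nor entanglement is shared. The fidelity of the code is
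\[
\bar F:=\sum_{x^n}p_{x^n}F(\rho_{x^n},\sigma_{x^n}),\qquad p_{x^n}:=\prod_ip_{x_i},\quad \rho_{x^n}:=\bigotimes_i\rho_{x_i}.
\]
Denote by $\Theta(R)$ the infimum of $\limsup\frac1n\log D$ over sequences of codes with $\limsup\frac1n\log L\le R$ and $\bar F\to1$. A classical message can be stored in a quantum register, so $\Theta(0)$ is the \emph{optimal visible compression rate}.

For pure signals this rate is given by Schumacher's theorem \cite{schumacher}. For mixed signals, finding it is Problem~3 of Barnum \emph{et al.} \cite{barnum}, in its visible, global-fidelity version. They achieved the rate $G(\omega)$ by compressing purifications and proved that the Holevo information is a lower bound. Even for two biased coins, that is, two commuting qubit states, they left the optimum open. Horodecki \cite{horodecki} gave a multi-letter formula and asked whether purifications suffice. Hayashi \cite{hayashi} showed that $\Theta(0)=\lim_n\frac1nE_p(\omega^{\otimes n})$. Here the \emph{entanglement of purification} $E_p(\sigma_{AB})$ is the least value of $S(AA')$ over purifications of $\sigma$ on $AA'BB'$ \cite{terhal}.

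This limit cannot simply be dropped, because $E_p$ is not additive in general \cite{krohn,werner}. Its R\'enyi versions of order below one fail to be additive already for classical two-qubit states \cite{negari}. The strong converse bounds in \cite{khanian} are likewise expressed through regularized quantities. If randomness is shared, the problem is a different one: the Holevo information is then achievable for commuting signals \cite{dur}, and Polloreno \cite{polloreno} has determined exactly when it is achievable.

We will use three known results. For a matrix $W$ with $\|W\|_2=1$, put $S[W]:=S(WW^*)$. For a distribution $P$ on $\{0,1\}\times\{1,\dots,d\}$, put $g(P):=S[\sqrt P]$, where $\sqrt P$ is the $2\times d$ matrix with entries $\sqrt{P(x,y)}$.

\begin{lem}[{\cite[Theorem 2]{adesso}}]\label{lem:AF}
Let $W$ satisfy $\|W\|_2=1$ and be partitioned into blocks $W_{xy}$, with two block rows and any number of block columns. Let $P(x,y):=\|W_{xy}\|_2^2$. Then, omitting zero blocks,
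\[
S[W]\ge g(P)+\sum_{x,y}P(x,y)\,S\big[W_{xy}/\sqrt{P(x,y)}\big].
\]
\end{lem}

\begin{lem}[\cite{fuchs}]\label{lem:FC}
For any two states $\rho_0,\rho_1$ there is an orthonormal basis $\{|y\rangle\}$ such that
$\sum_y\sqrt{\langle y|\rho_0|y\rangle\langle y|\rho_1|y\rangle}=F(\rho_0,\rho_1)$.
\end{lem}

In this basis, let $P(x,y):=p_x\langle y|\rho_x|y\rangle$. The matrix $\sqrt P\sqrt P^{\top}$ has diagonal $(p_0,p_1)$ and off-diagonal entry $\sqrt{p_0p_1}F(\rho_0,\rho_1)$. Hence
\begin{equation}
g(P)=G(\omega).\label{eq:gG}
\end{equation}

\begin{lem}[Soft covering \cite{ahlswede,cheng}]\label{lem:cover}
Let $\omega=\sum_u\pi_u\omega^u$ be a finite mixture of states, and let $R>S(\omega)-\sum_u\pi_uS(\omega^u)$. If $L=\lceil e^{nR}\rceil$ sequences $u^n(j)$ are drawn independently from $\pi^{n}$, then
$\mathbb{E}\big\|\frac1L\sum_j\bigotimes_i\omega^{u_i(j)}-\omega^{\otimes n}\big\|_1\to0$.
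\end{lem}

Our results are the following three theorems.

\begin{thm}\label{thm:rate}
For every source of two states, $\Theta(0)=G(\omega)$. Moreover, if $\delta>0$ and an $(n,L,D)$ code satisfies $\log(LD)\le n(G(\omega)-\delta)$, then
\[
\bar F\le\exp\Big(-\frac{n\delta^2}{1000\,d}\Big).
\]
\end{thm}

\begin{thm}\label{thm:tradeoff}
For every source of two states and every $R\ge0$,
\begin{equation}
\Theta(R)=\min\Big\{\sum_u\pi_uG(\omega^u):\ \sum_u\pi_u\omega^u=\omega,\ \ S(\omega)-\sum_u\pi_uS(\omega^u)\le R\Big\},\label{eq:tradeoff}
\end{equation}
where $\pi$ is a distribution and the $\omega^u$ are cq states on $XB$. At most $2d^2+2$ values of $u$ are needed.
\end{thm}

\begin{thm}\label{thm:coins}
Let $p_0=p_1=\frac12$, $\rho_0=\mathrm{diag}(1-\epsilon,\epsilon)$, and $\rho_1=\mathrm{diag}(\epsilon,1-\epsilon)$, with $0<\epsilon<\frac12$. Then
\[
\Theta\big((1-\epsilon)(\log2-\mathcal{E}(f))\big)=\mathcal{E}\big((1-\epsilon)f-\epsilon\big)\qquad\text{for }\ \frac{\epsilon}{1-\epsilon}\le f\le1 .
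\]
\end{thm}

Sections \ref{sec:rate}--\ref{sec:coins} contain the proofs, in this order. Lemma \ref{lem:AF}, which was established in order to compute the entanglement cost, is the main outside input. We apply it to one signal at a time, measuring each output in the basis of Lemma \ref{lem:FC}. This already gives the weak converse.

The strong converse needs more. Lemma \ref{lem:AF} is the derivative, at exponent $2$, of a Schatten norm inequality conjectured by Audenaert \cite{audenaert}. By itself it says nothing about any other fixed exponent when the blocks grow with $n$. We obtain a norm inequality whose error is uniform in the block sizes (Lemma \ref{lem:norm}). For this we use the Schwarz--Pick lemma and a commutator estimate in the manner of Rochberg and Weiss \cite{rochberg}.

For Theorem \ref{thm:coins} we must rule out time sharing. We do so by showing that a Lagrangian has only one maximizer. This way of identifying a convex envelope was used by Yu \cite{yu} for relative-entropy regions of the same binary source.

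The one-signal step also gives the following additivity statement, proved at the end of Section \ref{sec:tradeoff}.

\begin{cor}\label{cor:add}
For every cq state $\omega$ with binary $X$ and every bipartite state $\sigma$,
\[
E_p(\omega\otimes\sigma)=G(\omega)+E_p(\sigma).
\]
In particular, $E_p(\omega^{\otimes n})=nG(\omega)$ for all $n$.
\end{cor}

Thus, for two signals, the purification protocol of \cite{barnum} is optimal and Horodecki's question has a positive answer. Theorem \ref{thm:tradeoff} is a counterpart, for two mixed signals, of the pure-state tradeoff of Hayden, Jozsa, and Winter \cite{hayden}. The two ends of the curve in Theorem \ref{thm:coins} are
\[
\Theta(0)=h\Big(\frac12+\sqrt{\epsilon(1-\epsilon)}\Big),\qquad \Theta(C_{\mathrm W})=0,
\]
where $C_{\mathrm W}=(1-\epsilon)\big(\log2-\mathcal{E}(\frac{\epsilon}{1-\epsilon})\big)$ is Wyner's common information \cite{wyner}. For $\epsilon=0.1$, the mutual information, $\Theta(0)$, and $C_{\mathrm W}$ are about $0.531$, $0.722$, and $0.873$ bits. Apart from Remark \ref{rem:coins}, we make no claim about sources with three or more signals.

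\section{Proof of Theorem \ref{thm:rate}}\label{sec:rate}

The bound $\Theta(0)\le G(\omega)$ is from \cite{barnum}. It is also the case of a single $u$ in Section \ref{sec:ach}. It therefore suffices to prove the estimate on $\bar F$, which rests on the following lemma.

\begin{lem}\label{lem:norm}
Let $P$ be a distribution on $\{0,1\}\times\{1,\dots,d\}$, let $0<\beta\le\frac18$, and let $\frac1q=\frac12+\beta$. Every matrix $M$ partitioned into $2\times d$ blocks, of any sizes, satisfies
\[
\sum_{x,y}\sqrt{P(x,y)}\,\|M_{xy}\|_q\le\big(1-\beta g(P)+250\,d\beta^2\big)\|M\|_q .
\]
\end{lem}

Absorb the message into the quantum register $K$, which then has dimension $LD$. Let $|\tau_{x^n}\rangle_{A_2K}$ purify the state sent for $x^n$, and let $T:K\to B^nB'$ be a Stinespring isometry of the decoder. With $A:=A_1A_2$, form the unit vector
\begin{equation}
|\phi\rangle:=\sum_{x^n}\sqrt{p_{x^n}}\,|x^n\rangle_{X^n}|x^n\rangle_{A_1}\otimes(1\otimes T)|\tau_{x^n}\rangle .\label{eq:phi}
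\end{equation}
Its coefficient matrix $M$ across $X^nA:B^nB'$ has $\|M\|_2=1$ and rank at most $LD$. Hence $\|M\|_q\le(LD)^\beta$.

Use the basis of Lemma \ref{lem:FC} in every copy of $B$, and let $P$ be as in \eqref{eq:gG}. The blocks of $M$ satisfy $\|M_{x^ny^n}\|_2^2=p_{x^n}\langle y^n|\sigma_{x^n}|y^n\rangle$. A measurement does not decrease the fidelity, and $q<2$, so
\[
\bar F\le\sum_{x^n,y^n}\sqrt{P^n(x^n,y^n)}\,\|M_{x^ny^n}\|_2\le\sum_{x^n,y^n}\sqrt{P^n(x^n,y^n)}\,\|M_{x^ny^n}\|_q .
\]
Each submatrix $M_{x^{i-1}y^{i-1}}$ consists of the $2\times d$ blocks $M_{x^iy^i}$. Applying Lemma \ref{lem:norm} for $i=n,n-1,\dots,1$ gives
\[
\bar F\le\big(1-\beta G(\omega)+250d\beta^2\big)^n(LD)^\beta\le\exp\big(-n\beta\delta+250\,nd\beta^2\big).
\]
Choose $\beta=\delta/(500d)$. This is admissible since $\delta\le G(\omega)\le\log2$, and it proves the theorem.

\begin{rem}\label{rem:coins}
Transposition preserves singular values, so Lemma \ref{lem:norm} also holds for $N\times2$ blocks. The same proof therefore covers any number $N$ of commuting qubit states $\rho_x$. With $P(x,y)=p_x\langle y|\rho_x|y\rangle$ in the common eigenbasis, the optimal rate is $S[\sqrt P]$, and the strong converse holds with $N$ in place of $d$. This rate is achieved by compressing the canonical purifications of \cite[Remark 13]{barnum}.
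\end{rem}

\subsection{Proof of Lemma \ref{lem:norm}}

Write $\langle V,W\rangle:=\Tr V^*W$, and call $W$ a unit matrix if $\|W\|_2=1$. For a unit matrix with singular value decomposition $W=\sum_js_ju_jv_j^*$, $s_j>0$, define
\[
W^{[z]}:=\sum_js_j^{1+2z}u_jv_j^*,\qquad \dot W:=\frac{d}{dz}W^{[z]}\Big|_{z=0}.
\]
Then
\begin{equation}
\langle W,\dot W\rangle=-S[W],\qquad \|W^{[z]}\|_{1/(\frac12+\re z)}=1\quad\text{for }|\re z|<\tfrac12 .\label{eq:family}
\end{equation}
By homogeneity we may assume $\|M\|_q=1$, so that $M=W^{[\beta]}$ for a unit matrix $W$. Index the blocks by $e=(x,y)$, and put $l_e:=\sqrt{P(e)}$ and $r_e:=\|W_e\|_2$. Write $W_e=r_eU_e$ with $U_e$ a unit matrix, chosen arbitrarily if $r_e=0$.

\emph{Step 1: a commutator bound.} Fix $e$ and a unit matrix $V$ of the size of $W_e$. The functions
\[
\Phi(z):=\langle V^{[-\bar z]},(W^{[z]})_e\rangle,\qquad \Psi(z):=\langle V^{[-\bar z]},U_e^{[z]}\rangle
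\]
are entire. Passing to a block does not increase a Schatten norm. So \eqref{eq:family} and H\"older's inequality give $|\Phi|,|\Psi|\le1$ on the disc $|z|<\frac12$. Cauchy's estimates and the Schwarz--Pick lemma yield
\begin{equation}
|\Phi'(0)|\le2,\qquad|\Psi'(0)|\le2\big(1-|\Psi(0)|^2\big),\qquad|\Phi(\beta)-\Phi(0)-\beta\Phi'(0)|\le\sum_{j\ge2}(2\beta)^j\le8\beta^2 .\label{eq:cauchy}
\end{equation}
Put $C_e:=(\dot W)_e-r_e\dot U_e$. Differentiating $\Phi$ and $\Psi$, we find
\begin{equation}
\Phi'(0)=r_e\Psi'(0)+\langle V,C_e\rangle .\label{eq:deriv}
\end{equation}
Hence $|\langle V,C_e\rangle|\le4$ for every unit $V$, that is, $\|C_e\|_2\le4$. The numbers $c_e:=\re\langle U_e,C_e\rangle$ therefore satisfy $|c_e|\le4$. Let $Q(e):=r_e^2$. By \eqref{eq:family} and Lemma \ref{lem:AF},
\begin{equation}
\sum_er_ec_e=-S[W]+\sum_er_e^2S[U_e]\le-g(Q).\label{eq:entropy}
\end{equation}

\emph{Step 2: the norm of one block.} By duality of Schatten norms, we can choose the unit matrix $V$ so that $\Phi(\beta)=\langle V^{[-\beta]},M_e\rangle=\|M_e\|_q$. Let $\eta:=\|V-U_e\|_2\le2$. Then $\re\Psi(0)=1-\eta^2/2$ and $\Phi(0)=r_e\Psi(0)$. Since $1-|\Psi(0)|^2\le2(1-\re\Psi(0))$, we get $|\Psi'(0)|\le2\eta^2$. Also $\re\langle V,C_e\rangle\le c_e+4\eta$. From \eqref{eq:cauchy}, \eqref{eq:deriv}, and $\beta\le\frac18$,
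\[
\|M_e\|_q\le r_e-\tfrac14r_e\eta^2+4\beta\eta+\beta c_e+8\beta^2 .
\]
Multiply by $l_e\le1$ and put $\xi:=\sqrt{l_er_e}\,\eta$. We have
\[
l_e\eta=\xi+\sqrt{l_e}\big(\sqrt{l_e}-\sqrt{r_e}\big)\eta\le\xi+2|l_e-r_e|,\qquad -\tfrac14\xi^2+4\beta\xi\le16\beta^2,
\]
and $l_ec_e\le r_ec_e+4|l_e-r_e|$. Therefore
\begin{equation}
l_e\|M_e\|_q\le l_er_e+\beta r_ec_e+12\beta|l_e-r_e|+24\beta^2 .\label{eq:block}
\end{equation}

\emph{Step 3: summation.} Let $\Delta:=\|\sqrt P-\sqrt Q\|_2$. Then $\sum_el_er_e=1-\Delta^2/2$ and $\sum_e|l_e-r_e|\le\sqrt{2d}\,\Delta$. By Mirsky's inequality, the vectors of singular values of $\sqrt P$ and $\sqrt Q$ are within Euclidean distance $\Delta$. These vectors have at most two entries, and $s\mapsto-s^2\log s^2$ is $2$-Lipschitz on $[0,1]$. Hence $g(Q)\ge g(P)-2\sqrt2\,\Delta$. Summing \eqref{eq:block} over the $2d$ blocks and using \eqref{eq:entropy}, we obtain
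\[
\sum_el_e\|M_e\|_q\le1-\beta g(P)+14\sqrt{2d}\,\beta\Delta-\frac{\Delta^2}{2}+48d\beta^2\le1-\beta g(P)+244d\beta^2 .
\]
This proves Lemma \ref{lem:norm}.

\section{Proof of Theorem \ref{thm:tradeoff}}\label{sec:tradeoff}

Let $\mathcal C$ be the convex hull of the points $(\omega',S(\omega'),G(\omega'))$, where $\omega'$ ranges over the cq states on $XB$. These points form a compact subset of an affine space of dimension $2d^2+1$. So $\mathcal C$ is compact, the minimum in \eqref{eq:tradeoff} is attained, and Carath\'eodory's theorem gives the bound $2d^2+2$.

For a bipartite unit vector $\phi$, let $S[\phi]$ denote its entanglement entropy. The converse uses the following one-signal step.

\begin{lem}\label{lem:step}
Let $\phi$ be a unit vector on $XA:BB'$ whose marginal on $XB$ is a cq state $\omega'$. Measure $X$ in its standard basis, and measure $B$ in the basis that Lemma \ref{lem:FC} assigns to the two signals of $\omega'$. Let $P$ be the distribution of the outcomes, and let $\phi_{xy}$ be the resulting unit vectors on $A:B'$. Then
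\[
S[\phi]\ge G(\omega')+\sum_{x,y}P(x,y)S[\phi_{xy}].
\]
\end{lem}

\begin{IEEEproof}
Apply Lemma \ref{lem:AF} to the coefficient matrix of $\phi$ in these bases, and use \eqref{eq:gG}. If one value of $X$ has probability zero, any basis of $B$ will do, since then $g(P)=G(\omega')=0$.
\end{IEEEproof}

\subsection{Converse}

Take a sequence of codes with $\limsup\frac1n\log L\le R$ and $\bar F\to1$. Let $\Omega$ be the joint state of the message $J$, the sequence $X^n$, and the output $B^n$. Since $\bar F=F(\omega^{\otimes n},\Omega_{X^nB^n})$, we have $\|\Omega_{X^nB^n}-\omega^{\otimes n}\|_1\to0$. Fannes' inequality then gives $S(X^nB^n)_\Omega=nS(\omega)+o(n)$.

Given $J=j$, the construction \eqref{eq:phi}, with the conditional distribution of $X^n$, purifies the conditional state of $X^nB^n$ by a vector of Schmidt rank at most $D$. Apply Lemma \ref{lem:step} to $X_1B_1$, then to $X_2B_2$ in each resulting vector, and so on. The basis used for $B_i$ depends on
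\[
U_i:=(J,X^{i-1},Y^{i-1}),
\]
where $Y_k$ is the outcome obtained from $B_k$. Let $\omega_i^u$ be the state of $X_iB_i$ given $U_i=u$, which is a cq state. Averaging over $J$ and dropping the final nonnegative entropy, we get
\begin{equation}
\log D\ge\sum_{i=1}^n\mathbb{E}\,G(\omega_i^{U_i}).\label{eq:D}
\end{equation}
The variable $U_i$ is produced by a channel acting on $JX^{i-1}B^{i-1}$. By the chain rule and data processing,
\begin{align}
\log L\ge I(J;X^nB^n)&=S(X^nB^n)-\sum_{i=1}^nS(X_iB_i|JX^{i-1}B^{i-1})\nonumber\\
&\ge nS(\omega)-\sum_{i=1}^n\mathbb{E}\,S(\omega_i^{U_i})-o(n).\label{eq:L}
\end{align}
The point $\frac1n\sum_i\mathbb{E}\big(\omega_i^{U_i},S(\omega_i^{U_i}),G(\omega_i^{U_i})\big)$ lies in $\mathcal C$. Its first coordinate is $\frac1n\sum_i\Omega_{X_iB_i}$, which tends to $\omega$. By compactness, a subsequence converges to some $(\omega,s,\gamma)\in\mathcal C$. By \eqref{eq:D} and \eqref{eq:L}, $S(\omega)-s\le R$ and $\gamma\le\limsup\frac1n\log D$. This proves ``$\ge$'' in \eqref{eq:tradeoff}.

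\subsection{Achievability}\label{sec:ach}

We combine the likelihood encoder of \cite{cuff} with the compression of purifications in \cite{barnum}. Fix a feasible decomposition with $\omega^u=\sum_xp^u_x|x\rangle\langle x|\otimes\rho^u_x$. Let $\gamma:=\sum_u\pi_uG(\omega^u)$, and fix $\eta>0$. By Uhlmann's theorem, $\rho_0^u$ and $\rho_1^u$ have purifications $\psi^u_0,\psi^u_1$ with overlap $F(\rho_0^u,\rho_1^u)$. The state $\theta^u:=\sum_xp_x^u|\psi^u_x\rangle\langle\psi^u_x|$ then has entropy $G(\omega^u)$.

Draw $L=\lceil e^{n(R+\eta)}\rceil$ sequences $u^n(j)$ independently from $\pi^n$. Put $\theta_j:=\bigotimes_i\theta^{u_i(j)}$, and let $\Pi_j$ project onto its eigenspaces with eigenvalue at least $e^{-n(\gamma+\eta)}$. The rank of $\Pi_j$ is at most $e^{n(\gamma+\eta)}$, and $\mathbb{E}\Tr\theta_j\Pi_j\to1$ by the law of large numbers. Together with Lemma \ref{lem:cover}, this gives deterministic codebooks for which
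\begin{equation}
\frac1L\sum_j\Tr\theta_j\Pi_j\to1,\qquad\Big\|\frac1L\sum_j\bigotimes_i\omega^{u_i(j)}-\omega^{\otimes n}\Big\|_1\to0 .\label{eq:codebook}
\end{equation}

Consider first an idealized experiment. The message $J$ is uniform, and $X^n$ has distribution $\prod_ip^{u_i(J)}$ given $J$. The encoder sends $J$ and the normalized vector $\Pi_J\bigotimes_i|\psi^{u_i(J)}_{X_i}\rangle$, or an arbitrary state if this vector is zero. The decoder embeds the register into the range of $\Pi_J$ and discards the purifying systems. The mean squared overlap of the sent vector with the unprojected one is at least the first quantity in \eqref{eq:codebook}. So the resulting state $\Omega'_{X^nB^n}$ satisfies $\|\Omega'-\omega^{\otimes n}\|_1\to0$.

The actual encoder draws $J$ from its conditional distribution given $x^n$ in this experiment, arbitrarily if $x^n$ has probability zero there, and then acts as above. The resulting state $\Omega$ differs from $\Omega'$ only in the distribution of $X^n$. Hence $\|\Omega-\Omega'\|_1\le\|\omega^{\otimes n}-\Omega'\|_1\to0$, and $\bar F\to1$. Letting $\eta\to0$ sufficiently slowly with $n$ proves ``$\le$'' in \eqref{eq:tradeoff}.

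\subsection{Proof of Corollary \ref{cor:add}}

Apply Lemma \ref{lem:step} to any purification of $\omega\otimes\sigma$. Because the two factors are in a product state, every $\phi_{xy}$ is a purification of $\sigma$. Thus $S[\phi_{xy}]\ge E_p(\sigma)$, and $E_p(\omega\otimes\sigma)\ge G(\omega)+E_p(\sigma)$.

Conversely, let $\psi_0,\psi_1$ purify $\rho_0,\rho_1$ with overlap $F(\rho_0,\rho_1)$. Then $\sum_x\sqrt{p_x}|x\rangle|x\rangle\otimes|\psi_x\rangle$ purifies $\omega$ and has entanglement entropy $G(\omega)$. Tensoring it with purifications of $\sigma$ gives the reverse inequality.

\section{Proof of Theorem \ref{thm:coins}}\label{sec:coins}

Here $\omega$ is diagonal. Dephasing $B$ in every $\omega^u$ preserves their average, does not decrease $S(\omega^u)$, and does not increase $G(\omega^u)$. In \eqref{eq:tradeoff} we may therefore take each $\omega^u$ to be a distribution $Q$ on $\{0,1\}^2$, for which $G=g$. Describe $Q$ by a point $(t,f,w)\in[0,1]^3$ with
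\[
t=Q(0,1)+Q(1,0),\quad 2\sqrt{Q(0,0)Q(1,1)}=(1-t)f,\quad 2\sqrt{Q(0,1)Q(1,0)}=tw .
\]
Every point of the cube arises in this way. With $c:=(1-t)f-tw=2\det\sqrt Q$, we have
\[
S(Q)=h(t)+(1-t)\mathcal{E}(f)+t\mathcal{E}(w),\qquad g(Q)=\mathcal{E}(|c|).
\]

Fix $f_*\in[\frac{\epsilon}{1-\epsilon},1]$ and put $c_*:=(1-\epsilon)f_*-\epsilon$. Let $Q_*$ have parameters $(\epsilon,f_*,1)$. The source $\omega$ is the average of $Q_*$ and the distribution obtained by exchanging its two diagonal entries. Moreover,
\[
R_*:=S(\omega)-S(Q_*)=(1-\epsilon)(\log2-\mathcal{E}(f_*)).
\]
Hence $\Theta(R_*)\le\mathcal{E}(c_*)$. Equality is trivial if $c_*=0$, and it is Theorem \ref{thm:rate} if $f_*=1$.

Assume now that $0<c_*$ and $f_*<1$. The function $\mathcal{E}$ is continuously differentiable on $[0,1]$, with $\mathcal{E}'(0)=0$ and $\mathcal{E}'>0$ on $(0,1]$; see \eqref{eq:k} below. Define
\[
N(f):=\log2-\mathcal{E}(f)+(1+f)\mathcal{E}'(f),\qquad
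\lambda:=\frac{\mathcal{E}'(f_*)}{\mathcal{E}'(c_*)}>0,\qquad
\nu:=\log\frac{1-\epsilon}{\epsilon}+N(f_*)>0 .
\]

\begin{lem}\label{lem:unique}
The Lagrangian $\mathcal L(t,f,w):=S(Q)-\lambda g(Q)-\nu t$ has the unique maximizer $(\epsilon,f_*,1)$ on $[0,1]^3$.
\end{lem}

In any decomposition that is feasible at $R_*$, the mean of $t$ is $\epsilon$ and the mean of $S(Q)$ is at least $S(Q_*)$. Averaging the inequality $\mathcal L\le\mathcal L(\epsilon,f_*,1)$ shows that the mean of $g(Q)$ is at least $\mathcal{E}(c_*)$. Theorem \ref{thm:coins} thus follows from Lemma \ref{lem:unique}.

\subsection{Proof of Lemma \ref{lem:unique}}

A maximizer $(t,f,w)$ exists by continuity.

\emph{Step 1: location of a maximizer.} The map $(t,f,w)\mapsto(1-t,w,f)$ preserves $S$ and $g$. Since $\nu>0$, it follows that $t\le\frac12$. Also $t>0$, because $h'(0^+)=\infty$ while all other terms of $\mathcal L$ are Lipschitz in $t$. If $c\le0$, one of the following cases occurs, and each contradicts maximality.
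\begin{enumerate}
\item If $f=1$, then $t=\frac12$ and $w=1$. At this point $\partial_t\mathcal L=-\nu\ne0$.
\item If $f<1$ and $c<0$, then raising $f$ raises $S$ and lowers $g$.
\item If $0<f<1$ and $c=0$, then $\partial_f\mathcal L=(1-t)\mathcal{E}'(f)>0$.
\item If $f=c=0$, then $w=0$. Raising $f$ and $w$ together so that $c$ stays zero raises $S$.
\end{enumerate}
Hence $c>0$, and in particular $f>0$. Then $w=1$, since otherwise raising $w$ would raise $S$ and lower $g$.

The first-order conditions are now $\partial_f\mathcal L\ge0$, with equality if $f<1$, and
\[
\partial_t\mathcal L=\log\frac{1-t}{t}+\log2-\mathcal{E}(f)+\lambda(1+f)\mathcal{E}'(c)-\nu=0 .
\]
They imply
\begin{equation}
\lambda\mathcal{E}'(c)\le\mathcal{E}'(f),\qquad\nu\le\log\frac{1-t}{t}+N(f),\label{eq:kkt}
\end{equation}
with equality in both if $f<1$.

\emph{Step 2: a change of variables.} Put $a:=\frac{1-f}{1+f}$ and $b:=\frac{1-c}{1+c}$, so that $0\le a<b<1$. From $1+c=(1-t)(1+f)$ we get $\frac{1-t}{t}=\frac{1+a}{b-a}$. Differentiating $\mathcal{E}$ gives $\mathcal{E}'(f)=k(a)$ and $\mathcal{E}'(c)=k(b)$, where
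\begin{equation}
k(a):=(1-a)\frac{\operatorname{artanh}\sqrt a}{\sqrt a}=1-\sum_{j\ge1}\frac{2a^j}{4j^2-1}.\label{eq:k}
\end{equation}
The function $k$ is continuous, strictly decreasing, and strictly concave on $[0,1]$, with $k(0)=1$ and $k(1)=0$. For $a\in[0,1)$, define
\[
m(a):=\log(1+a)+N\Big(\frac{1-a}{1+a}\Big),\qquad \hat b(a):=a+e^{m(a)-\nu}.
\]
Then \eqref{eq:kkt} reads
\begin{equation}
\lambda k(b)\le k(a),\qquad b\le\hat b(a),\label{eq:kkt2}
\end{equation}
with equality in both if $a>0$. By the choice of $\lambda$ and $\nu$, the pair $(a_*,b_*)$ corresponding to $(f_*,c_*)$ satisfies both equalities, and $0<a_*<b_*<1$.

\emph{Step 3: uniqueness.} Since $N'(f)=(1+f)\mathcal{E}''(f)$, we have $m'(a)=\frac{1+2k'(a)}{1+a}$. Concavity and $k(1)=0$ give $(1-a)k'(a)\ge-k(a)\ge-1$, and hence $m'(a)\ge k'(a)$. At every point where $\hat b=\hat b(a)\le1$, it follows that
\begin{equation}
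\hat b'=1+(\hat b-a)m'(a)\ge1+(\hat b-a)\frac{k'(a)}{k(a)}>\frac{k(\hat b)}{k(a)}\ge0 .\label{eq:slope}
\end{equation}
Here the first inequality uses $k'<0$ and $k\le1$, and the second uses strict concavity. So $\hat b$ cannot return below $1$ once it has reached $1$. The set $\mathcal I:=\{a\in[0,1):\hat b(a)<1\}$ is therefore an interval containing $[0,a_*]$.

On $\mathcal I$, the ratio $\kappa(a):=k(\hat b(a))/k(a)$ is strictly decreasing, because by \eqref{eq:slope},
\[
\frac{\kappa'}{\kappa}=\frac{k'(\hat b)\,\hat b'}{k(\hat b)}-\frac{k'(a)}{k(a)}<\frac{k'(\hat b)-k'(a)}{k(a)}<0 .
\]
If the maximizer had $a=0$, then \eqref{eq:kkt2} would give $\kappa(0)\le k(b)\le1/\lambda=\kappa(a_*)$, which is impossible. Hence $a>0$, and both relations in \eqref{eq:kkt2} are equalities. Then $a\in\mathcal I$ and $\kappa(a)=1/\lambda$, so $a=a_*$ and $b=b_*$. This means $(t,f,w)=(\epsilon,f_*,1)$, which proves Lemma \ref{lem:unique}.

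\end{document}
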